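\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\MM}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title{Hooley's conjecture for almost all moduli: past the exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
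Hooley conjectured that the variance $G(x;q)$ of the primes up to $x$ among the residue classes modulo $q$ is asymptotic to $x\log q$. Fiorilli and Martin showed that this fails for very small $q$, while Friedlander and Goldston proved under GRH that it holds for almost all $q\ge x^{3/4+\eps}$. We prove under GRH that it holds for almost all moduli, and for almost all prime moduli, in the range $x^{2/3-\delta}\le q\le x$, where $\delta>0$ is absolute.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

For $x\ge q\ge 3$, the irregularity of the primes modulo $q$ is measured by the variance
\[
G(x;q):=\sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\sum_{\substack{p\le x\\ p\equiv a\bmod q}}\log p-\frac x{\phi(q)}\Big|^2=\frac1{\phi(q)}\sum_{\chi\bmod q}|\theta(x,\chi)-\one_{\chi=\chi_0}x|^2,
\]
or by its variant $V_\Lambda(x;q):=\phi(q)^{-1}\sum_{\chi\ne\chi_0}|\psi(x,\chi)|^2$. Its average over $q\le Q$ was bounded by Barban, Davenport and Halberstam~\cite{B,DH} and evaluated by Montgomery and Hooley~\cite{Mo,Ho}. Under the generalized Riemann hypothesis for Dirichlet $L$-functions (GRH), this average is asymptotic to $x\log Q$ for $x^{1/2+\eps}\le Q\le x$; see~\cite{Ho,GV}.

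Hooley~\cite{HoM} conjectured that no average is needed, that is,
\begin{equation}\label{hooley}
G(x;q)\sim x\log q .
\end{equation}
Fiorilli and Martin~\cite{FM} showed that even the upper bound $G(x;q)\ll x\log q$ fails in the range $q\le\log\log x$. For $q\ge(\log\log x)^{1+\eps}$ the asymptotic is expected to hold~\cite{Fi}, and a function field analogue was proved by Keating and Rudnick~\cite{KR}. However, \eqref{hooley} is not known for all $q$ in any range. Under GRH, Friedlander and Goldston~\cite{FG} obtained a lower bound of the right order for every $q\ge x^{2/3+\eps}$, and they proved~\eqref{hooley} for almost all $q\ge x^{3/4+\eps}$ (see also~\cite{GY,V}). Our main result takes the asymptotic below both exponents.

\begin{theorem}\label{main}
Assume GRH. There is an absolute constant $\delta>0$ with the following property. For each fixed $\eps>0$, and uniformly for $x^{2/3-\delta}\le Q\le x$ as $x\to\infty$, we have
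\[
|G(x;q)-x\log q|\le\eps x\log q
\]
for all but $o(Q)$ integers $q\in(Q/2,Q]$. The same is true of $V_\Lambda(x;q)$.
\end{theorem}

The exceptional set in Theorem~\ref{main} could contain every prime. Our second result shows that it does not, and gives the Montgomery--Hooley asymptotic for prime moduli in the same range.

\begin{theorem}\label{primes}
Assume GRH. Uniformly for $x^{2/3-\delta}\le Q\le x$,
\[
\sum_{\substack{Q/2<q\le Q\\ q\text{ prime}}}|G(x;q)-x\log q|=o(Qx),
\]
and likewise for $V_\Lambda(x;q)$. In particular, \eqref{hooley} holds for almost all primes $q\in(Q/2,Q]$.
\end{theorem}

\begin{remark}
A proof of GRH was recently announced by Alp\"oge, and a written account is given in~\cite{Liu}. Granting it, both theorems are unconditional. We keep GRH as a stated hypothesis.
\end{remark}

\begin{remark}
The exponent $2/3$ is a natural barrier. The mean square of $G(x;q)$ over $q\asymp Q$ is the mean square, over about $Q^3$ pairs of characters, of a sum with about $x^2$ terms. For $Q<x^{2/3}$ the sum is longer than the family, and orthogonality no longer evaluates it. Our $\delta$ is effective but very small, and we have not computed it. We do not reach the exponent $1/2$, and we prove nothing about any single prescribed modulus.
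\end{remark}

We now outline the proof. We must show that $\sum_q\lambda_qG(x;q)$ is small for an arbitrary bounded oscillating sequence $\lambda_q$. As in the work of Harper and Soundararajan~\cite{HS} and its predecessors, this sum is a minor arc integral $\int|\wh S|^2W$, where $\wh S$ is the exponential sum over primes. The weight $W$ is bounded, and it is small outside a set of measure about $U^{-2}$, where $U=Q/\sqrt x$. The difficulty is that $\wh S$ might concentrate on this set. In Section~\ref{s2} we exclude this, by a positivity argument, for sums of length less than $Q^{3/2}$. The rest of the paper shortens the sum over primes to that length, by two devices.

The first device removes a prime variable $p\asymp P$. In Section~\ref{s4} we show that multiplication by $W$ nearly commutes with the dilations $\alpha\mapsto p\alpha$. If it did not, there would be a sparse subset of the circle whose dilates by all these primes essentially coincide. In Section~\ref{s3} we prove that such a set is dense in some set $\{\alpha:\|r\alpha\|\le\Delta\}$, and GRH forbids this. That proof lifts approximate relations $p'\alpha\approx p\alpha'$ to finer scales. This idea is due to Matom\"aki, Radziwi\l\l\ and Tao~\cite{MRT} and Walsh~\cite{W1,W2}, who have one frequency for each short interval; here there are polynomially many frequencies at once. (Dilations by primes are applied to the $L^1$ norm of exponential sums in~\cite{PR}.) The natural range of the argument is $P\le U$, but its losses are polynomial, so it extends to $P\le U^{1+c}$.

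The second device, in Section~\ref{s5}, treats a smooth variable $m\asymp M$ with $M>\sqrt{x/Q}$. We apply the functional equation, use the commutation on the dual side, and transform back. The outcome is that a condition $p\mid m$ may be inserted at the cost of a factor $p$, in the spirit of~\cite{Tao}. This creates a prime variable, which the first device removes.

When $Q=x^{2/3}$, both $U$ and $\sqrt{x/Q}$ equal $x^{1/6}$. The extra factor $U^c$ makes the two ranges overlap for slightly smaller $Q$. In Section~\ref{s6} we combine them using Linnik's identity~\cite{Li}, prove our main technical result (Theorem~\ref{tech}), and deduce Theorems~\ref{main} and~\ref{primes}.

\section{Farey weights and the exponent $2/3$}\label{s2}

In this section we convert weighted sums of variances into minor arc integrals, and bound these integrals for sequences shorter than $Q^{3/2}$. We assume GRH from now on.

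We write $A\la B$ for $|A|\le x^{o(1)}B$, and call a quantity \emph{negligible} if it is $O_C(x^{-C})$ for every $C$. Rapidly decaying sums and integrals are truncated at height $x^{o(1)}$, with the exponent tending to zero slowly enough that the tails are negligible. Let $\T=\mathbb R/\Z$, and let $\|\cdot\|$ be the distance to the nearest integer. For a sequence $F$, put $\wh F(\alpha)=\sum F(n)e(n\alpha)$ and $F(\chi)=\sum F(n)\chi(n)$. For a function on $\mathbb R$, put $\wh w(t)=\int w(u)e(-tu)\,du$. A star restricts a sum to reduced residues or to primitive characters.

The constant $\delta$ is chosen in Section~\ref{s5}. Fix $\eta>0$, sufficiently small in terms of $\delta$, and let
\[
L=x^\eta,\qquad Y=L^{100},\qquad z=L^{200},\qquad x^{2/3-2\delta}\le Q\le x .
\]
An integer is \emph{rough} if it has no prime factor $\le z$. Let $\xi$ be a primitive character of conductor $k\le L$; it will account for the small prime factors of the modulus. All estimates are uniform in $Q$ and $\xi$. A \emph{length} is a number $X$ with $1\le X\le Q^2x^{-\delta}$. We define
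\[
\MM_X(Z)=\{\alpha\in\T:\|r\alpha\|\le Z/Q\text{ for some }1\le r\le ZX/Q\},\qquad \mm_X(Z)=\T\setminus\MM_X(Z),
\]
and we omit $Z$ when $Z=Y$.

A \emph{factor of size $N$} is a function on $\mathbb N$ of the form $v(n)$ or $v(n)\one_{n\text{ prime}}$, where $v\colon\mathbb R\to\mathbb C$ is supported in $[N/4,N]$ and has total variation $\la1$. The indicator function of one integer is an example. A sequence on $\Z$ is \emph{standard of length $X$} if it is a sum of $x^{o(1)}$ sequences $\xi(n)(f_1*\dots*f_j)(\pm n)$, where $j=O(1)$ and the $f_i$ are factors whose sizes have product at most $X$. Such a sequence is $\la1$ and is supported on $0<|n|\le X$.

\begin{lemma}\label{grh}
Let $F$ be standard of length $X$, and let $r\le x^2$. For $(b,r)=1$ we can write
$\wh F(b/r+\beta)=\ol\xi(b)\M_r(\beta)+E_r(b,\beta)$, where $\M_r=0$ unless $k\mid r$, and
\[
\M_r(\beta)\la\frac{\sqrt k\,X}{r(1+X|\beta|)},\qquad
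\sums_{b\bmod r}\int_{-T/X}^{T/X}|E_r(b,\beta)|^2d\beta\la rT,\qquad
\sums_{b\bmod r}\ol\chi(b)E_r(b,0)\la\sqrt{rX}
\]
for all $1\le T\le x^2$ and all $\chi\bmod r$.
\end{lemma}

\begin{proof}
We may suppose that $F=\xi f$ with $f=f_1*\dots*f_j$. If $\chi$ is induced by the primitive character $\chi^*\bmod r^*$, then the usual evaluation of Gauss sums gives
\begin{equation}\label{gauss}
\sum_{b\bmod r}\ol\chi(b)\wh F\Big(\frac br+\beta\Big)=\tau(\ol{\chi^*})\sum_{t\mid r/r^*}t\,\xi(t)\,(\mu\ol{\chi^*})\Big(\frac r{r^*t}\Big)\sum_nf(tn)(\chi^*\xi)(n)e(tn\beta).
\end{equation}
The inner sum is $\int e(t\beta u)$ against a measure supported on $u\asymp X_1$, where $X_1\le X/t$. We claim that this measure is $g(u)\,du+d\nu$, where $g$ has total variation $\la1$ and vanishes unless $\chi^*=\ol\xi$, and where
\[
\tilde\nu(\tau):=\int u^{i\tau}d\nu\la\sqrt{X_1}\qquad(|\tau|\le x^{3}).
\]
For a single factor twisted by a character, this follows by partial summation from GRH and its consequence, the Lindel\"of hypothesis. (For factors of bounded size we take $g=0$.) The property is preserved by multiplicative convolution, since convolving $g$ with a measure $\nu'$ multiplies its total variation by at most $\int|d\nu'|/u\la1$. Finally, $f(tn)$ is the sum over $t=t_1\cdots t_j$ of the convolutions of the functions $f_i(t_in)\one_{(n,t_{i+1}\cdots t_j)=1}$. This proves the claim.

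Let $\phi(r)\M_r(\beta)$ be the contribution of the functions $g$ to~\eqref{gauss}. Its bound follows from $\wh g(-t\beta)\la\min(X/t,1/|t\beta|)$. For $|\beta|\le T/X_1$, Mellin inversion and integration by parts show that, in $\int e(\beta u)\,d\nu$, we may replace $d\nu$ by
\[
\frac{w(u/X_1)}{2\pi u}\int_{|\tau|\le x^{o(1)}T}\tilde\nu(\tau)u^{-i\tau}d\tau\,du
\]
with negligible error, where $w$ is a smooth cutoff. Two applications of Plancherel's theorem give $\int_{|\beta|\le T/X_1}|\int e(\beta u)d\nu|^2d\beta\la T$. Since $r^*t\le r$, the contribution of the measures $\nu$ to~\eqref{gauss} is $\la\sqrt{rX}$ at $\beta=0$, and its square has integral $\la rT$ over $|\beta|\le T/X$. The lemma follows by orthogonality of characters.
\end{proof}

We call a function $\Phi\ge0$ on $\T$ \emph{diffuse} if
\begin{equation}\label{diffuse}
\int_{\|r\alpha\|\le T/X}\Phi(\alpha)^2d\alpha\la T\qquad(r\in\mathbb N,\ T\ge r).
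\end{equation}

\begin{lemma}\label{split}
If $F$ is standard of length $X$, then $|\wh F|\one_{\mm_X}=\Phi_1+\Phi_2$, where $\Phi_1$ is diffuse, $0\le\Phi_2\le Q/L$, and $\Phi_1\Phi_2=0$.
\end{lemma}

\begin{proof}
Let $\Phi_1$ be the part where $|\wh F|>Q/L$. By Parseval we may assume $T\le X$. If $\|r\alpha\|\le T/X$, then $\alpha=b/r'+\beta$ with $r'\mid r$, $(b,r')=1$ and $|\beta|\le T/(rX)$. If also $\alpha\in\mm_X$, then $r'(1+X|\beta|)\ge YX/Q$, so $\M_{r'}(\beta)\la\sqrt kQ/Y$. Thus $\Phi_1(\alpha)\le2|E_{r'}(b,\beta)|$, and Lemma~\ref{grh} bounds the integral in~\eqref{diffuse} by $x^{o(1)}\sum_{r'\mid r}r'T/r$.
\end{proof}

A \emph{weight} is a sequence with $|\lambda_q|\le1$ supported on the rough integers in $[Q/4,4Q]$. It is \emph{balanced} if $\sum_{q\le u}\lambda_q\la QL^{-20}$ for all $u$. We will study the form
\[
\B(F,F')=\frac1Q\sum_q\frac{\lambda_q}q\sums_{\chi\bmod q}F(\chi)\ol{F'(\chi)} .
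\]
Fix a smooth even function $\omega$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. With $c_q$ denoting Ramanujan's sum, put
\[
W_X^+(\alpha)=\frac XQ\sum_q\frac{\lambda_q}q\sum_{\substack{a\in\Z\\(a,q)=1}}\wh\omega\Big(X\Big(\alpha-\frac aq\Big)\Big)=\frac1Q\sum_n\omega\Big(\frac nX\Big)e(n\alpha)\sum_q\frac{\lambda_qc_q(n)}q .
\]
Let $W_X$ be $W_X^+$ with its constant term removed. That term does not depend on $X$, and it is $\la L^{-20}$ if $\lambda$ is balanced. The fractions $a/q$ are $\gg Q^{-2}$ apart, and $|c_q(n)|\le(q,n)$. Hence, for $X'\asymp X\ll Q^2$,
\begin{equation}\label{W}
W_X^+,W_X\ll1,\qquad W_X(\alpha)-W_{X'}(\alpha')\ll X\|\alpha-\alpha'\|+\Big|\frac{X'}X-1\Big|,\qquad\|W_X\|_2^2\la\frac X{Q^2}.
\end{equation}
If $F$ and $F'$ are standard of length $X$, then
\begin{equation}\label{transfer}
\int_\T\wh F\,\ol{\wh{F'}}\,W_X^+=\frac1Q\sum_q\frac{\lambda_q}q\sums_{a\bmod q}\wh F\Big(\frac aq\Big)\ol{\wh{F'}\Big(\frac aq\Big)}=\B(F,F')+O\Big(\frac{x^{o(1)}X}z\Big).
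\end{equation}
The second equality follows from Parseval's identity modulo $q$ and Lemma~\ref{grh}, because only $O(Q/z)$ characters to a rough modulus are imprimitive, and $\M_q(0)$ contributes $\la X^2/Q^2$.

\begin{lemma}\label{major}
Let $\lambda$ be balanced, let $F,F'$ be standard of length $X\ge x^{1/6}$, and let $p$ be $1$ or a prime $\le2L^2$. Then
\[
\int_{\MM_X}\wh F(\alpha)\ol{\wh{F'}(\alpha)}W_{X/p}(p\alpha)\,d\alpha\la XL^{-5}.
\]
In particular,
\begin{equation}\label{minor}
\B(F,F')=\int_{\mm_X}\wh F\,\ol{\wh{F'}}\,W_X+O(x^{o(1)}XL^{-5}).
\end{equation}
\end{lemma}

\begin{proof}
The set $\MM_X$ is the disjoint union of the arcs $|\alpha-b/r|\le Y/(rQ)$ with $r\le YX/Q$ and $(b,r)=1$. The integral of $|E_r|^2$ over all these arcs is $\la Y^2X^2/Q^2\le Y^2Xx^{-\delta}$, so we may replace $\wh F\,\ol{\wh{F'}}$ by $\M_r\ol{\M'_r}$. We have $\sum_r\phi(r)\int|\M_r\M'_r|\la X$, and the range $|\beta|>L^5/X$ contributes $\la XL^{-5}$. As $b$ varies, $pb/r$ runs evenly over the reduced fractions with denominator $r/(r,p)$. Put $N=X/p$. It therefore suffices to prove that $\sum^*_bW_N^+(b/r+\beta)\la rL^{-10}$ when $|\beta|\le L^5/N$ and
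\begin{equation}\label{range}
r\le2L^2YN/Q,\qquad|\beta|\le2L^2Y/(rQ).
\end{equation}

Under~\eqref{range} alone, and for any weight, we have with negligible error
\begin{equation}\label{average}
\sums_{b\bmod r}W_N^+\Big(\frac br+\beta\Big)=\frac NQ\sum_{(q,r)=1}\frac{\lambda_q}q\sum_{\substack{j\ne0\\(j,r)=1}}\wh\omega\Big(N\Big(\beta+\frac j{qr}\Big)\Big).
\end{equation}
Indeed, $j=bq-ar$ is nonzero because $r<q$, and only $|j|<z$ matters. As $q$ is rough, this forces $(q,r)=1$ and makes the condition $(a,q)=1$ automatic.

If $|\beta|\le L^5/N$, then only $|j|\la L^5Qr/N$ matters. The coefficient of $\lambda_q$ in~\eqref{average}, as a function of a real variable $q\asymp Q$, then has size and total variation $\la L^{10}r/Q$. Only $O(Q/z)$ rough $q$ have $(q,r)>1$, so partial summation gives the required bound.
\end{proof}

The next proposition is where the exponent $2/3$ appears. The idea is that GRH bounds a certain count of near coincidences at every scale, while one coincidence produces many at a larger scale.

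\begin{proposition}\label{base}
If $F$ is standard of length $X\le Q^{3/2}x^{-\delta}$, then $\int_{\mm_X}|\wh F|^2|W_X|\la X/L$ for every weight.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{split}. The part $\Phi_2$ contributes at most $\|\Phi_2\|_\infty\|\Phi_2\|_2\|W_X\|_2\la X/L$. Let $f$ be the measure $X^{-1}\Phi_1^2\,d\alpha$, so that $f(\T)\la1$ and
\begin{equation}\label{f}
f\{\|r\alpha\|\le\Delta\}\la\Delta+r/X .
\end{equation}
Dropping the condition $(a,q)=1$ in $W_X^+$ adds fractions whose denominators $r\mid q$ satisfy $r\le q/z$. By~\eqref{f}, this changes it by $\la1/z$ in $L^1(f)$. So we may replace $W_X$ by
\[
\widetilde W(\alpha)=\frac1Q\sum_q\lambda_q\sum_{h\ne0}\omega\Big(\frac{hq}X\Big)e(hq\alpha).
\]
Write $|\widetilde W|$ as $\widetilde W$ times a unimodular function, apply Cauchy--Schwarz in $q$ with a smooth majorant supported in $[Q/8,8Q]$, and sum over $q$. Up to a negligible term, this gives
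\[
\Big(\int|\widetilde W|\,df\Big)^2\ll\mathcal N:=\sum_{0<|h|,|h'|\le24X/Q}(f\times f)\{\|h\alpha-h'\alpha'\|\le L/Q\}.
\]
We may assume $24X\ge Q$. Put $H_1=24L^2X/Q$ and $Q_1=Q/L^3$. Replace $(h,h')$ by $(th,th')$ for each $1\le t\le L^2$. Any pair arises $\la1$ times in this way, so
\[
L^2\mathcal N\la\sum_{|h|,|h'|\le H_1}(f\times f)\{\|h\alpha-h'\alpha'\|\le1/Q_1\}\ll\frac1{Q_1}\sum_{|r|\ll Q_1}\Big|\int\sum_hw\Big(\frac h{H_1}\Big)e(hr\alpha)\,df\Big|^2,
\]
where $w\ge\one_{[-1,1]}$ is a Schwartz function with $\wh w$ compactly supported. The integral is $\la H_1$ when $r=0$. When $r\ne0$ it is $\ll H_1f\{\|r\alpha\|\ll1/H_1\}\la1$, by~\eqref{f}. Hence $L^2\mathcal N\la1+H_1^2/Q_1\ll1$.
\end{proof}

\section{Sets with small dilates by primes}\label{s3}

This section contains the combinatorial core of the paper, and it does not use GRH. Let $\cP$ be the set of primes in $(P,2P]$. Families of points may contain repetitions.

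\begin{lemma}\label{count}
Let $K\ge1$ and $P^3\le X\le x^{O(1)}$. Let $B$ and $\Theta$ be finite families in $\T$, with at most $K$ points in any interval of length $1/X$ and $P/X$ respectively. With $\alpha,\alpha'\in B$, $\theta,\theta'\in\Theta$ and $p,p'\in\cP$, we have
\begin{align}
\#\{(\alpha,\theta,p):\|p\alpha-\theta\|\le KP/X\}&\la K^{O(1)}\big(P\sqrt{|B||\Theta|}+P^2|B||\Theta|/X\big),\label{c1}\\
\#\{(\alpha,\alpha',p):\|p\alpha-p\alpha'\|\le KP/X\}&\la K^{O(1)}\big(P|B|+P^2|B|^2/X\big),\label{c2}\\
\#\{(\theta,\theta',p,p'):\|p'\theta-p\theta'\|\le KP^2/X\}&\la K^{O(1)}\big(P^2|\Theta|+P^4|\Theta|^2/X\big).\label{c3}
\end{align}
\end{lemma}

\begin{proof}
Write $\wh B(n)=\sum_\alpha e(n\alpha)$, and similarly for $\Theta$. By Fej\'er majorants, the three counts are at most $O(K^{O(1)})$ times
\[
\frac PX\sum_{|n|\le X/P}|\wh\Theta(n)|\sum_p|\wh B(pn)|,\qquad\frac PX\sum_{|n|\le X/P}\sum_p|\wh B(pn)|^2,\qquad\frac{P^2}X\sum_{|n|\le X/P^2}\Big|\sum_p\wh\Theta(pn)\Big|^2 .
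\]
The terms $n=0$ give the second term in each bound. For the others, use Cauchy--Schwarz, the fact that each integer $pn\neq0$ arises $\la1$ times, and the large sieve bounds $\sum_{|n|\le2X}|\wh B(n)|^2\ll KX|B|$ and $\sum_{|n|\le2X/P}|\wh\Theta(n)|^2\ll KX|\Theta|/P$.
\end{proof}

A \emph{$(K,R,X)$-system} consists of finite families $B,\Theta$ in $\T$ and, for each $p\in\cP$, an injection $\pi_p$ from a subfamily $B_p\subset B$ into $\Theta$, such that
\begin{enumerate}
\item[(S1)] $1\le|B|,|\Theta|\le R\le KX/P^2$ and $\sum_p|B_p|\ge PR/K$;
\item[(S2)] $\|p\alpha-\pi_p\alpha\|\le KP/X$ for all $\alpha\in B_p$;
\item[(S3)] any interval of length $P/X$ contains at most $K$ points of $\Theta$.
\end{enumerate}
The system is \emph{$\kappa$-thin} if $\#\{\alpha\in B:\|r\alpha\|\le T/X\}\le\kappa T$ whenever $r\in\mathbb N$ and $T\ge r$. In the rest of this section, $K$ exceeds a fixed positive power of $x$, and $x$ is large, so that factors $x^{o(1)}$ are absorbed into $K$.

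\begin{lemma}\label{lift}
Suppose that $P^3\le X\le x^{O(1)}$ and $K^{10}\le P$. If there is a $\kappa$-thin $(K,R,X)$-system, then there is a $2\kappa$-thin $(K^{O(1)},K^{O(1)}R,PX)$-system, with absolute constants in the exponents.
\end{lemma}

\begin{proof}
For $p,p'\in\cP$, put
\[
B'=\{(\alpha,\alpha'):\pi_{p'}\alpha=\pi_p\alpha'\},\qquad\Theta'=\{(\theta,\theta'):\|p'\theta-p\theta'\|\le8KP^2/X\}.
\]
An element of $B'$ is determined by $\alpha$. For $\ell\in\cP$, put $B'_\ell=B'\cap(B_\ell\times B_\ell)$ and $\pi'_\ell=\pi_\ell\times\pi_\ell$. By (S2), this is an injection of $B'_\ell$ into $\Theta'$.

We first choose $p$ and $p'$. Let $d(\alpha)=\#\{p:\alpha\in B_p\}$, and let $n(\ell,\theta)$ count the pairs $(p,\alpha)$ with $\alpha\in B_p\cap B_\ell$ and $\pi_p\alpha=\theta$. Then $\sum n(\ell,\theta)=\sum d(\alpha)^2\ge P^2R/K^2$, whence
\[
\sum_{p,p'}\sum_\ell|B'_\ell|=\sum_{\ell,\theta}n(\ell,\theta)^2\ge P^3R/K^4 .
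\]
Each pair $(p,p')$ contributes at most $PR$, so at least $P^2/(2K^4)$ pairs have $\sum_\ell|B'_\ell|\ge PR/(2K^4)$. By~\eqref{c3} and (S1), $\sum_{p,p'}|\Theta'|\le K^{O(1)}P^2R$. We may therefore fix such a pair with $p\ne p'$ and $|\Theta'|\le K^{O(1)}R$.

We now place $B'$ and $\Theta'$ on the circle. Given $(u,u')\in\T^2$, there is a point $\gamma$ with $p\gamma=u$ and $\|p'\gamma-u'\|=\|p'u-pu'\|/p$, because $(p,p')=1$. We identify each element $(u,u')$ of $B'$ or $\Theta'$ with such a point. Coprimality also gives
\begin{equation}\label{unique}
\|p\gamma\|,\|p'\gamma\|\le\Delta<1/(4P)\quad\Longrightarrow\quad\|\gamma\|\le\Delta/P .
\end{equation}
If $\gamma\in B'_\ell$ and $\vartheta=\pi'_\ell\gamma$, then both $p(\ell\gamma-\vartheta)$ and $p'(\ell\gamma-\vartheta)$ are $O(KP/X)$ modulo~$1$. So $\|\ell\gamma-\vartheta\|\ll K/X$ by~\eqref{unique}, which is (S2) at scale $PX$. If $\vartheta\in\Theta'$ lies in a given interval of length $1/X$, then $\theta$ and $\theta'$ lie in given intervals of length $O(KP/X)$, which yields (S3). Finally, $\|r\gamma\|\le T/(PX)$ implies $\|r\alpha\|\le2T/X$, so the new system is $2\kappa$-thin.
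\end{proof}

Each application of Lemma~\ref{lift} refines the scale while hardly increasing the number of points. After enough steps the points are forced to be close to rationals.

\begin{proposition}\label{inverse}
Suppose that $P^3\le X\le P^A$ and $X\le x^2$. If there is a $\kappa$-thin $(K,R,X)$-system, then $\kappa\ge K^{-C}$, where $C$ depends only on $A$.
\end{proposition}

\begin{proof}
Since $\kappa\ge1/X$, we may assume that $K$ is less than any given power of $P$ depending on $A$. Put $j=\lceil3A\rceil$ and $Z=P^j\ge X^3$. Applying Lemma~\ref{lift} $O(A)$ times gives an $O_A(\kappa)$-thin $(K_1,R_1,X_1)$-system with $K_1=K^{O_A(1)}$, $R_1\le X$ and $Z^5\le X_1\le x^{O_A(1)}$. We work in this system, and let implied constants depend on~$A$.

Consider walks $\alpha_0,\dots,\alpha_j$ in $B$, labelled by primes with $\pi_{p_i}\alpha_{i-1}=\pi_{p'_i}\alpha_i$. The matrix counting single steps is positive semidefinite, and by (S1) the sum of its entries is at least $R_1(P/K_1)^2$. By Jensen's inequality there are at least $R_1(P/K_1)^{2j}$ walks. A walk is determined by $\alpha_0$ and its labels. With $u=\prod p_i$ and $u'=\prod p'_i$, its endpoints $\alpha,\alpha'$ satisfy
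\begin{equation}\label{walk}
\|u\alpha-u'\alpha'\|\le\Delta,\qquad Z\le u,u'\le2^jZ,
\end{equation}
where $\Delta\asymp K_1Z/X_1$. So if $N(\alpha,\alpha')$ is the number of solutions $(u,u')$ of~\eqref{walk}, then
\begin{equation}\label{many}
\sum_{\alpha,\alpha'}N(\alpha,\alpha')\gg R_1Z^2K_1^{-2j}.
\end{equation}
This remains true if we keep only the pairs with $N(\alpha,\alpha')\ge Z^2/X^2$.

For such a pair, some $u'$ occurs with $\gg Z/X^2$ values of $u$, two of which differ by $O(X^2)$. Hence $\alpha=b/r+\beta$ with $(b,r)=1$, $r\ll X^2$ and $|\beta|\le2\Delta$. This representation is unique. Likewise $\alpha'=b'/r'+\beta'$. Since $Z\Delta=o(X^{-4})$, any solution of~\eqref{walk} satisfies
\[
ub/r\equiv u'b'/r'\pmod1,\qquad|u\beta-u'\beta'|\le\Delta .
\]
Put $T=1+X_1|\beta|$ and $T'=1+X_1|\beta'|$, so that $T'\ll K_1T$. The number $u'$ must be a multiple of $r'/(r,r')$. Given $u'$, the number $u$ lies in one class modulo $r$ and in an interval of length $O(K_1Z/T)$. Thus $N(\alpha,\alpha')\ll Z+K_1Z^2(r,r')/(rr'T)$. The first term may be dropped for our pairs, and so
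\[
N(\alpha,\alpha')\ll K_1^2Z^2\frac{(r,r')}{rr'\sqrt{TT'}} .
\]
Let $n(r,T)$ be the number of these $\alpha$ with denominator $r$ and with $T$ in a given dyadic range. Thinness gives $n(r,T)\ll\kappa rT$. By~\eqref{many}, Cauchy--Schwarz and the divisor bound,
\[
R_1K_1^{-2j-2}\ll\sum_gg\Big(\sum_{g\mid r}\sum_T\frac{n(r,T)}{r\sqrt T}\Big)^2\la\sum_{r,T}\frac{n(r,T)^2}{rT}\ll\kappa R_1 .\qedhere
\]
\end{proof}

\section{Commuting the weight with dilations}\label{s4}

We now apply Proposition~\ref{inverse} to the difference
\[
D_p(\alpha)=W_X(\alpha)-W_{X/p}(p\alpha).
\]
We will need one simple inequality. If the functions $\Psi_p$ on $\T$ have total variation $x^{O(1)}$, then, up to a negligible term,
\begin{equation}\label{dilate}
\Big\|\sum_{p\in\cP}\Big(\Psi_p(p\,\cdot)-\int_\T\Psi_p\Big)\Big\|_2^2\la\sum_{p\in\cP}\|\Psi_p\|_2^2 .
\end{equation}
Indeed, the $n$th Fourier coefficient on the left is a sum of $O(\log2|n|)$ terms indexed by $p\mid n$, and very large $n$ contribute negligibly.

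\begin{proposition}\label{comm}
For each $A\ge3$ there is a constant $c=c(A)>0$ with the following property. Let $F$ and $\Gamma$ be standard of lengths $X$ and $X/P$, and put $U=Q/\sqrt X$. If $P^3\le X\le P^A$ and $P\le U^{1+c}$, then for every weight,
\[
\sum_{p\in\cP}\int_{\mm_X}|\wh F(\alpha)\wh\Gamma(p\alpha)D_p(\alpha)|\,d\alpha\la X(U^{-c}+L^{-1}).
\]
\end{proposition}

\begin{proof}
Take $c\le1/10$, and put $N=X/P$, $K=U^c$ and $\varrho=K^{-1}+L^{-1}$. Note that $U\ge x^{\delta/2}$ and $\sqrt P/U\le K^{-2}$. Apply Lemma~\ref{split} to $F$. By~\eqref{dilate} and~\eqref{W}, the part $\Phi_2$ contributes
\[
\la\|\Phi_2W_X\|_2\sqrt{PN}+\|\Phi_2W_X\|_1P\sqrt N+\frac QL\sum_p\|\wh\Gamma W_{X/p}\|_1\la\frac XL+\frac{X\sqrt P}U .
\]
Suppose that the part $\Phi_1$ contributes at least $\varrho X$. We will construct a thin system.

\emph{Step 1: discretization.} Divide $\T$ into $\lceil X\rceil$ equal intervals $I_\alpha$ with centres $\alpha$, and also into $\lceil N\rceil$ equal intervals with centres $\theta$. Let $\pi_p\alpha$ be a centre $\theta$ nearest to $p\alpha$. Put
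\begin{gather*}
f(\alpha)^2=X\int_{I_\alpha}\Phi_1^2,\qquad g(\theta)=\sup_{\|\theta'-\theta\|\le2/N}|\wh\Gamma(\theta')|,\qquad D(\alpha,p)=\sup_{I_\alpha}|D_p|,\\
n(\alpha)=1+\#\{1\le h\le4PX/Q:\|h\alpha\|\le6P/Q\}.
\end{gather*}
By~\eqref{diffuse}, $\sum f^2\la X^2$ and $\sum nf^2\la X^2(1+P^2/U^2)\ll K^2X^2$. The large sieve gives $\sum g^2\la N^2$. Our supposition implies that $\sum_{\alpha,p}f(\alpha)g(\pi_p\alpha)D(\alpha,p)\gg\varrho X^2$.

By dyadic subdivision there is a set $\E$ of pairs $(\alpha,p)$ on which $f(\alpha)$, $g(\pi_p\alpha)$, $D(\alpha,p)$ and $n(\alpha)$ have orders $f_0,g_0,D_0,n_0$, with $f_0g_0D_0|\E|\ga\varrho X^2$. Let $B$ and $\Theta$ be the sets of points $\alpha$ and $\pi_p\alpha$ that occur, and put $a=f_0\sqrt{|B|}/X\la1$. Then
\begin{equation}\label{level}
aD_0\,\frac{|\E|}{P\sqrt{|B||\Theta|}}\ga\varrho .
\end{equation}
The large sieve, applied to $W_X(\alpha)$ and to each $W_{X/p}(p\alpha)$, gives $D_0^2|B|\la X/U^2$. Since $|\Theta|\ll N$, the bound~\eqref{c1} shows that the fraction in~\eqref{level} is $\la1+\sqrt P/(UD_0)$. Hence $aD_0\ga\varrho$. As $D_0\ll1$, we obtain
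\begin{equation}\label{facts}
a,D_0\ga\varrho,\qquad|\E|\ga\frac{P\sqrt{|B||\Theta|}}K,\qquad|B|\la\frac{K^2X}{U^2},\qquad n_0\la K^4 .
\end{equation}
Moreover, for $T\ge r$, the bound~\eqref{diffuse} gives
\begin{equation}\label{thin}
\#\{\alpha\in B:\|r\alpha\|\le T/X\}\la XT/f_0^2\la K^4U^{-2}T .
\end{equation}

\emph{Step 2: each $\theta$ equals $\pi_p\alpha$ for at most $K^{O(1)}P$ pairs in $\E$.} Fix $\theta$. For each such pair choose $\alpha'\in I_\alpha$ with $|D_p(\alpha')|\asymp D_0$. Losing a factor $O(K^4)$, we may assume that every $p\alpha'$ is within $K^{-2}/N$ of one real number $\vartheta$ modulo $1$, and that every $X/p$ is $N_1(1+O(K^{-2}))$ for one number $N_1$. Then $\alpha'$ is within $K^{-2}/X$ of $(\vartheta+j)/p$ for some $j\bmod p$, and each $(p,j)$ arises $O(1)$ times. Let $J$ be the number of these $(p,j)$. By~\eqref{W}, each satisfies
\[
\Big|W_{pN_1}\Big(\frac{\vartheta+j}p\Big)-W_{N_1}(\vartheta)\Big|\gg D_0 .
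\]
In the definition of $W^+_{pN_1}$, moduli $q$ divisible by $p$ occur only if $p>z$. Their fractions are $\gg p/Q^2$ apart, so they contribute $O(1/z+U^{-2})=o(D_0)$. For the other $q$, replace the numerator $a'$ by $b=pa'-jq$. We find that
\[
\Big|\sum_{q,b}c(q,b)\sum_{s=1}^{p-1}e\Big(\frac{s(b+jq)}p\Big)\Big|\gg D_0,\qquad c(q,b)=\frac{N_1\lambda_q}{Qq}\one_{(b,q)=1}\,\wh\omega\Big(N_1\Big(\vartheta-\frac bq\Big)\Big).
\]
Choose $w(t)\asymp(1+|t|)^{-2}$ with $\wh w$ supported in $[-1,1]$. Then $c(q,b)\ll\mathcal K(q,b)$, where $\mathcal K(q,b)=NQ^{-2}w(q/Q)w(N(b-q\vartheta)/Q)$. By Cauchy--Schwarz, for suitable $|\epsilon_{p,j}|=1$,
\begin{equation}\label{cs}
(JD_0)^2\ll\Big(\sum_{q,b\in\Z}\mathcal K(q,b)\Big)\Big(\sum_{q,b\in\Z}\mathcal K(q,b)\Big|\sum_{p,j}\epsilon_{p,j}\sum_{s=1}^{p-1}e\Big(\frac{s(b+jq)}p\Big)\Big|^2\Big).
\end{equation}
By Poisson summation, the second factor is at most a constant times the number of tuples $(p,j,s,p',j',s',y_1,y_2)$ with
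\[
(y_1,y_2)\equiv\frac sp(j,1)-\frac{s'}{p'}(j',1)\pmod{\Z^2},\qquad|y_2|\le\frac NQ,\qquad|y_1+\vartheta y_2|\le\frac1Q .
\]
The integer $h=pp'y_2$ satisfies $|h|\le4PX/Q$ and $h(\vartheta+j)/p\equiv p'(y_1+\vartheta y_2)\pmod1$. Therefore $\|h\alpha\|\le6P/Q$, and there are $O(n_0)$ choices of $h$ for each $(p,j)$. Next choose either a prime $p'\ne p$, or $p'=p$ together with $s$. In both cases $h$ determines $s$ and $s'$. The last inequality then determines $y_1\in sj/p+\frac1{p'}\Z$, and hence $j'$. So the second factor in~\eqref{cs} is $O(JPn_0)$.

The first factor is bounded by counting integer points $(y_1,y_2)$ in the same region. Taking $h=py_2$ shows that it is $O(n_0)$. Thus $J\ll Pn_0^2/D_0^2\le K^{O(1)}P$, as claimed.

\emph{Step 3: the system.} We have $|\E|\le P|B|$ and $|\E|\le K^{O(1)}P|\Theta|$. Put $R=\max(|B|,|\Theta|)$. By~\eqref{facts}, $|B|$ and $|\Theta|$ agree to within a factor $K^{O(1)}$, so
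\[
|\E|\ge K^{-O(1)}PR,\qquad R\le K^{O(1)}X/U^2\le K^{O(1)}X/P^2 .
\]
By~\eqref{c2} and Cauchy--Schwarz, $(p,\pi_p\alpha)$ takes at least $K^{-O(1)}PR$ distinct values on $\E$. Keeping one pair for each value makes every $\pi_p$ injective. We obtain a $(K^{O(1)},R,X)$-system, which is $K^5U^{-2}$-thin by~\eqref{thin}. Proposition~\ref{inverse} now gives $U^2\le K^{O_A(1)}$. This is false if $c$ is small enough in terms of $A$.
\end{proof}

Let $\cP_0$ be the set of primes in $(L^2,2L^2]$. For $p\in\cP_0$, write $T_pF(n)=\one_{p\mid n}F(n/p)$ and $T_p^*F(n)=F(pn)$. These operations preserve standard sequences, multiplying and dividing the length by $p$. (For $T_p^*$, use inclusion--exclusion on the set of variables divisible by $p$.)

\begin{lemma}\label{adjoint}
Let $\lambda$ be balanced, and let $F$ and $\Gamma$ be standard of lengths $X\ge x^{1/6}$ and $X/(2L^2)$. Then, for some $c=c(\eta)>0$,
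\[
\sum_{p\in\cP_0}|\B(T_p\Gamma,F)-\B(\Gamma,T_p^*F)|\ll Xx^{-c}.
\]
\end{lemma}

\begin{proof}
By~\eqref{transfer} at lengths $X$ and $X/p$, the difference is $\int_\T\wh\Gamma(p\alpha)\ol{\wh F(\alpha)}D_p(\alpha)\,d\alpha$, with an error $\la XL^{-20}$. Use Lemma~\ref{major} on $\MM_X$, and Proposition~\ref{comm} with $P=L^2$ and $A=1/\eta$ on $\mm_X$.
\end{proof}

\section{Prime variables and the functional equation}\label{s5}

In this section we shorten the two types of sums into which the primes will be decomposed. Put $y=x^{1/6+11\delta}$. With $c(8)$ as in Proposition~\ref{comm}, we fix $0<\delta<10^{-3}$ so that
\begin{equation}\label{delta}
\tfrac16+11\delta<(1+c(8))\big(\tfrac16-2\delta\big).
\end{equation}
Fix $\sigma>0$. A sequence is of \emph{type II and length $X\ll x$} if it equals $\xi\cdot(a_1*\dots*a_j*g)$, where $j\ge0$, each $a_i$ is a factor supported on the primes in $(P_i,2P_i]$ with $x^\sigma\le P_i\le y$, and $\xi g$ is standard of length $X/\prod(2P_i)\ll x^{1-5\delta}$.

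\begin{lemma}\label{typeII}
If $F$ is of type II and length $X$, then $\int_{\mm_X}|\wh FW_X|^2\ll Xx^{-c}$ for every weight, where $c>0$ depends only on $\sigma$ and $\eta$.
\end{lemma}

\begin{proof}
We use induction on $j\le2/\sigma$. If $X\le x^{1-4\delta}$, which includes the case $j=0$, then Proposition~\ref{base} applies. Otherwise write $F=(\xi a_1)*\Gamma$ and $P=P_1$, so that $\Gamma$ is of type II and length $X/p$ for each $p\in\cP$. Put $\Psi_p=|\wh\Gamma W_{X/p}|\one_{\mm_{X/p}}$. Since $\alpha\in\mm_X$ implies $p\alpha\in\mm_{X/p}$,
\[
\int_{\mm_X}|\wh FW_X|^2\la\sum_p\int_{\mm_X}|\wh F(\alpha)\wh\Gamma(p\alpha)D_p(\alpha)|\,d\alpha+\int_\T|\wh F(\alpha)W_X(\alpha)|\sum_p\Psi_p(p\alpha)\,d\alpha .
\]
We have $U\gg x^{1/6-2\delta}$, so Proposition~\ref{comm} applies to the first term. Indeed, if $P\le x^{1/7}$, then $P\le U$ and we take $A=2/\sigma$; otherwise we take $A=8$ and use~\eqref{delta}. By~\eqref{dilate}, the second term is
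\[
\la\sqrt X\Big(\sum_p\|\Psi_p\|_2^2\Big)^{1/2}+\|\wh FW_X\|_1\sum_p\|\Psi_p\|_1 .
\]
The induction hypothesis handles the first of these terms, and the second is $\la X^2/Q^2$ by~\eqref{W}.
\end{proof}

A sequence is of \emph{type I with parameter $M$} if it equals $\xi\cdot(w(\cdot/M)*g)$, where $w$ is smooth and supported in $[1/4,1]$ with each derivative $\la1$, and $\xi g$ is standard of length $O(x/M)$.

\begin{lemma}\label{typeI}
Let $Q\le x^{4/5}$ and let $\lambda$ be balanced. Let $F$ and $F'$ be of type I, with data $(w,g,M)$ and $(w_1,g_1,M_1)$, where $M,M_1\ge x^{1/6+5\delta}$. Suppose that $g_1$ vanishes on the multiples of every prime in $\cP_0$. Then $\B(F,F')\ll x^{1-c_0}$, where $c_0>0$ depends only on $\eta$.
\end{lemma}

\begin{proof}
For $p=1$ or $p\in\cP_0$, let $F_p$ be obtained from $F$ by restricting the smooth variable to multiples of $p$. Assuming only that $M\ge x^{1/6}L^{-3}$ in place of the stated bound on $M$, we will show that
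\begin{equation}\label{insert}
\B(F,F')=\frac1{|\cP_0|}\sum_{p\in\cP_0}p\,\B(F_p,F')+O(x^{1-c}),\qquad c=c(\eta)>0,
\end{equation}
unless $\B(F,F')$ is already negligible.

If $\chi$ is primitive to a rough modulus $q$, then $\chi'=\chi\xi$ is primitive modulo $kq$. By Poisson summation,
\[
p\sum_{p\mid m}\chi'(m)w\Big(\frac mM\Big)=\chi'(p)\frac{M\tau(\chi')}{kq}\sum_{l\ne0}\ol{\chi'}(l)\,\wh w\Big(\frac{lM}{pkq}\Big).
\]
In particular, $\B(F,F')$ is negligible unless $M,M_1\le LkQ$. Define the dual sequences
\[
\Gamma_q(n)=\xi(n)\sum_{ld=n}\ol{\wh{w_1}\Big(\frac{lM_1}{kq}\Big)}g(d),\qquad\Gamma'_t(n)=\xi(n)\sum_{ld=n}\ol{\wh w\Big(\frac{lM}{kt}\Big)}g_1(d)\qquad(n\ne0).
\]
When we transform both smooth variables, the root numbers cancel:
\[
pF_p(\chi)\ol{F'(\chi)}=\frac{MM_1}{kq}\,\xi(p)\,(T_p\Gamma_q)(\chi)\,\ol{\Gamma'_{pq}(\chi)} .
\]
The hypothesis on $g_1$ gives $T_p^*\Gamma'_{pq}=\xi(p)\Gamma'_q$. Also $|\xi(p)|=1$, because $p>k$. Subtracting the case $p=1$, we obtain
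\[
\big(pF_p(\chi)-F(\chi)\big)\ol{F'(\chi)}=\frac{MM_1}{kq}\xi(p)\Big((T_p\Gamma_q)(\chi)\ol{\Gamma'_{pq}(\chi)}-\Gamma_q(\chi)\ol{(T_p^*\Gamma'_{pq})(\chi)}\Big).
\]
Apply Mellin inversion in $q\asymp Q$ and in $pq\asymp L^2Q$. Up to negligible errors, this writes $\Gamma_q$ and $\Gamma'_{pq}$ as integrals, over $|\tau|,|\tau'|\la1$, of $q^{i\tau}$ and $(pq)^{i\tau'}$ times standard sequences independent of $p$ and $q$. Their lengths are $X^*/(2L^2)$ and $X^*$, where
\[
X^*=x^{o(1)}\frac{L^2kQx}{MM_1},\qquad x^{1/6}\le X^*\le L^7Qx^{2/3-5\delta}\le Q^2x^{-\delta}.
\]
The weight $\lambda_qq^{i(\tau+\tau')}Q/(4q)$ is balanced, by partial summation. Lemma~\ref{adjoint} therefore gives
\[
\sum_{p\in\cP_0}|p\,\B(F_p,F')-\B(F,F')|\la\frac{MM_1}{kQ}X^*x^{-c}\la L^2x^{1-c},
\]
and~\eqref{insert} follows after decreasing $c$.

In $F_p$, write $m=pm'$ and separate $p$ from $m'$ by Mellin inversion. Then $|\cP_0|^{-1}\sum_ppF_p$ becomes a superposition, of total mass $\la1$, of type I sequences with parameter $\asymp M/L^2$. In these, $g$ is replaced by $a*g$ for a factor $a$ supported on $\cP_0$. Apply this procedure $\lceil5\delta/(2\eta)\rceil$ times, leaving $F'$ unchanged. The parameter stays above $x^{1/6}L^{-3}$, and the resulting sequences are of type II and length $\asymp x$, with $\sigma=2\eta$. We conclude by~\eqref{minor}, Cauchy--Schwarz and Lemma~\ref{typeII}.
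\end{proof}

\section{The variance of primes}\label{s6}

We now turn to the standard sequence $S(n)=\xi(n)\one_{n\text{ prime}}\one_{n\le x}\log n$, for which $S(\chi)=\theta(x,\chi\xi)$. We first need bounds for $W_X^+$ that lose no logarithm.

\begin{lemma}\label{sieve}
Let $v\ge0$ be smooth and supported in $[Q/8,8Q]$, with $v^{(j)}\ll_j(L^{20}/Q)^j$ for $j\ge0$. Put $\bar v=Q^{-1}\sum_{q\text{ rough}}v(q)$ and $Z=x^{\sqrt\eta}$. For large $x$, the following hold with absolute implied constants.
\begin{enumerate}
\item[(a)] If $|\lambda_q|\le v(q)$, then $W_X^+\ll\bar v+1/L$ on $\mm_X$.
\item[(b)] If $\lambda_q=v(q)$ for all rough $q$, then $W_x^+=(1+O(\sqrt\eta))\bar v+O(1/L)$ on $\mm_x(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\ge0$ be a Schwartz function, $Z'\in\{Y,Z\}$, $\alpha\in\mm_X(Z')$ and $d\le\sqrt{Z'}$. Then
\[
\frac XQ\sum_{d\mid q}\frac{v(q)}q\sum_{a\in\Z}w\Big(X\Big(\alpha-\frac aq\Big)\Big)=\frac1Q\sum_h\sum_{d\mid q}v(q)\wh w\Big(\frac{hq}X\Big)e(hq\alpha)=\frac{\wh w(0)}{dQ}\int v
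\]
with negligible error, because $\|hd\alpha\|>Z'/Q$ for every $h\ne0$ that matters. Now sieve over $q$ by the primes up to $z$. If $Z'=Z$, then the fundamental lemma~\cite[Chapter 7]{HR} shows that the sum over rough $q$ is
\[
(1+O(\sqrt\eta))\,\wh w(0)\prod_{p\le z}\Big(1-\frac1p\Big)\frac1Q\int v,
\]
again with negligible error. The same argument evaluates $\bar v$. If $Z'=Y$, then an upper bound sieve gives this order of magnitude. Since $|\wh\omega|$ has a Schwartz majorant, (a) follows.

For (b), write $\wh\omega$ as a difference of nonnegative Schwartz functions. It remains to remove the unreduced fractions $a/q$. These reduce to $b/r$ with $r\le4Q/z$. Only those within $x^{-1+o(1)}$ of $\alpha$ matter, and they have $r\ga Zx/Q$. There are $\la1+R^2/x$ such fractions with $r\asymp R$, each arising from $O(Q/R)$ moduli. Their contribution is therefore $\la1/Z+1/z$.
\end{proof}

\begin{proposition}\label{balanced}
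If $\lambda$ is balanced, then $\B(S,S)=o(x)$.
\end{proposition}

\begin{proof}
For $Q>x^{4/5}$, use~\eqref{minor} and Proposition~\ref{base}. Now assume $Q\le x^{4/5}$. Take $c_0\le\eta$ as in Lemma~\ref{typeI}. Fix $\eps>0$, and then fix $\sigma>0$ sufficiently small in terms of $\eps$ and $c_0$.

Let $\mathsf p_1$ be the indicator function of the primes in $(x^\sigma,y]\setminus\cP_0$, and $\mathsf p_2$ that of the primes in $(y,x]$. With powers and exponentials taken for Dirichlet convolution, put
\[
\mu_1=\exp(-\mathsf p_1),\qquad\rho=\exp(\mathsf p_1+\mathsf p_2),\qquad\rho_2=\exp(\mathsf p_2)-\one_{\{1\}},\qquad h=\sum_{i=0}^4\frac{(-1)^i}{i+1}\rho_2^{\,i}.
\]
These functions are bounded on $[1,x]$. Since $y^6>x$, Linnik's identity reads $\mathsf p_2=\rho_2*h$ on $[1,x]$. Also $\rho_2(n)=(\mu_1*\rho)(n)$ for $n>1$, and $\rho_2$ vanishes on $[1,y]$. Let $\omega_1$ be a smooth approximation to $\one_{[0,1]}$ supported in $(0,1)$. Let $\omega_2$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Both take values in $[0,1]$. Then
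\[
S_1(n)=\xi(n)\omega_1\Big(\frac nx\Big)\log n\sum_{n=dml}\mu_1(d)\rho(m)h(l)\,\omega_2\Big(\frac{dm}y\Big)
\]
satisfies $\|S-S_1\|_2^2\le\eps^2x\log x$ for a suitable $\omega_1$.

Let $S_{II}$ be obtained by inserting $\omega_2(d/x^{5\delta})$ into this sum. After dyadic subdivision of the primes and Mellin inversion of the cutoffs, $S_{II}$ is a superposition of type II sequences of total mass $\la1$.

In $S_1-S_{II}$ we have $m\ge x^{1/6+6\delta}/2$. Let $S_I$ be obtained from $S_1-S_{II}$ by replacing $\rho(m)$ with $\nu(m)=\sum_{t\mid m}\beta_t$. Here $\beta_t$ are Selberg's weights for sifting by the primes up to $x^\sigma$, supported on $t\le\mathcal D=x^{c_0/4}$, with $\beta_1=1$ and $|\beta_t|\le1$. Then $S_I$ is a superposition, of total mass $\la\mathcal D$, of type I sequences with smooth variable $m/t$ and parameter at least $x^{1/6+5\delta}$. The cofactor $tdl$ has no prime factor in $\cP_0$.

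Put $s=c_0/(4\sigma)$. By the fundamental lemma for Selberg's sieve~\cite[Chapter 7]{HR}, for $u\ge x^{1/6}$ both $\sum_{m\le u}\nu(m)^2$ and the number of $m\le u$ free of primes $\le x^\sigma$ are
\[
(1+O(s^{-s/2}))\,u\prod_{p\le x^\sigma}(1-1/p).
\]
For these sifted $m\le x$ we have $\nu(m)=1$. We also have $\rho(m)=1$ with $o(u/\log x)$ exceptions, and $\rho$ vanishes on unsifted integers. Hence $\sum_{m\le u}|\rho(m)-\nu(m)|^2\ll s^{-s/2}u/(\sigma\log x)$ for $x^{1/6}\le u\le x$. Each $n\le x$ admits at most $3^{1/\sigma}$ pairs $(d,l)$, and $\sum1/(dl)\ll1/\sigma$. By Cauchy--Schwarz,
\[
\|S_1-S_{II}-S_I\|_2^2\ll3^{1/\sigma}\sigma^{-2}s^{-s/2}\,x\log x ,
\]
which is at most $\eps^2x\log x$ by our choice of $\sigma$.

Let $X\asymp x$ be a common length for all these sequences, and put $I(F,F')=\int_{\mm_X}\wh F\,\ol{\wh{F'}}W_X$. By Lemma~\ref{typeII}, $I(S_{II},F)$ and $I(F,S_{II})$ are $o(x)$ whenever $\|F\|_2^2\la x$. By Lemma~\ref{typeI} and~\eqref{minor}, $I(S_I,S_I)\la\mathcal D^2x^{1-c_0}$, which is also $o(x)$. Lemma~\ref{sieve}(a) gives $I(F,F')\ll\|F\|_2\|F'\|_2/\log z$. Therefore $I(S,S)\ll\eps x/\eta+o(x)$. Since $\eps$ was arbitrary, the proposition follows from~\eqref{minor}.
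\end{proof}

Our main technical result evaluates the variance against an arbitrary nonnegative weight.

\begin{theorem}\label{tech}
Let $0\le\lambda_q\le1$ be supported on the rough integers in $(Q/2,Q]$. For each fixed sufficiently small $\eta$, and uniformly in $Q$, $\xi$ and $\lambda$,
\[
\sum_q\frac{\lambda_q}q\sums_{\chi\bmod q}|\theta(x,\chi\xi)|^2=\Big(1+O\Big(\frac{\sqrt\eta\,k^2}{\phi(k)^2}\Big)\Big)x\log Q\sum_q\lambda_q+o(Qx),
\]
where the $O$-constant is absolute.
\end{theorem}

\begin{proof}
Take a smooth partition of unity $(u_i)$ at scale $QL^{-20}$. Choose $t_i\in[0,1]$ with $\sum_q\lambda_qu_i(q)=t_i\sum_{q\text{ rough}}u_i(q)$, and put $v=\sum t_iu_i$. Then $Q\bar v=\sum\lambda_q$, and $\lambda_q-v(q)\one_{q\text{ rough}}$ is balanced. By Proposition~\ref{balanced} and~\eqref{transfer}, it remains to evaluate $\int|\wh S|^2W_x^+$ for the weight $v(q)\one_{q\text{ rough}}$.

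For $F=S$, only $t=1$ gives a main term in~\eqref{gauss}, so we may take $|\M_r(\beta)|=m_r|\int_0^xe(\beta u)\,du|$. Here $m_r=\sqrt k/\phi(r)$ if $r=kr'$ with $r'$ squarefree and coprime to $k$, and $m_r=0$ otherwise. Put $H=x/Q$ and $Z=x^{\sqrt\eta}$. We use the standard estimate
\[
\frac k{\phi(k)}\sum_{r'\le R,\ (r',k)=1}\frac{\mu(r')^2}{\phi(r')}=\log R+O(\log2k).
\]
For $Z'\in\{Y,Z\}$, the errors $E_r$ are handled as in Lemma~\ref{major}, and we obtain
\[
\int_{\MM_x(Z')}|\wh S|^2=\sum_{r\le Z'H}\phi(r)m_r^2\Big(x+O\Big(\frac{rQ}{Z'}\Big)\Big)+o(x)=x\log H+O(x\log Z).
\]
Since $\int_\T|\wh S|^2=x\log x+O(x)$, the two parts of Lemma~\ref{sieve} give
\[
\int_{\mm_x}|\wh S|^2W_x^+=(1+O(\sqrt\eta))\,\bar v\,x\log Q+o(x).
\]
On $\MM_x$ we use~\eqref{average}. Up to $o(x)$, the contribution of these arcs is
\[
\ll\bar vH\sum_{r\le YH}m_r^2\sum_{j\ne0}\frac x{(1+H|j|/r)^2}\ll\bar vx\sum_{r\le YH}m_r^2\,r\min\Big(1,\frac rH\Big)\ll\frac{k^2}{\phi(k)^2}\,\bar vx\log Y .\qedhere
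\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{primes}]
Let $x^{2/3-\delta}\le Q\le x$. Suppose that $q=q_0q_1\in(Q/2,Q]$, where $q_0\le L$ and $q_1$ is rough. Under GRH each term in the character expansion of $G(x;q)$ is $O(x\log^4x)$, and only a proportion $O(1/z)$ of the characters modulo $q_1$ are imprimitive. Hence
\begin{equation}\label{factor}
G(x;q)=\frac1{\phi(q_0)}\sum_{k\mid q_0}\ \sums_{\xi\bmod k}\ \frac1{q_1}\sums_{\chi\bmod q_1}|\theta(x,\chi\xi)|^2+o(x).
\end{equation}
The same formula holds for $V_\Lambda(x;q)$, since $\psi(x,\chi)-\theta(x,\chi)\ll x^{1/3}$ for all but the $x^{o(1)}$ real characters.

Fix $q_0$, and apply Theorem~\ref{tech} with $Q/q_0$ in place of $Q$. For any set $\mathcal Q$ of such moduli $q$ with this $q_0$, we obtain from~\eqref{factor} that
\begin{equation}\label{final}
\sum_{q\in\mathcal Q}|G(x;q)-x\log q|\ll\sqrt\eta\,\frac{q_0^2}{\phi(q_0)^2}\,|\mathcal Q|\,x\log Q+o\Big(\frac{Qx}{q_0}\Big),
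\end{equation}
on treating separately the $q$ for which the difference is positive and negative. Taking $q_0=1$ and letting $\mathcal Q$ be the set of primes proves Theorem~\ref{primes}, because $\eta$ is arbitrarily small.

For Theorem~\ref{main}, fix a large integer $J$. All but $O(Q/J)$ of the integers $q\le Q$ have $q/\phi(q)\le J$. Let $\mathcal Q$ be the set of exceptional moduli with this property and with a given $q_0$. If $\eta$ is small in terms of $\eps$ and $J$, then~\eqref{final} gives $|\mathcal Q|=o(Q/(q_0\log x))$. Summing over $q_0\le L$ gives $o(Q)$ exceptions.

It remains to show that most $q$ have such a factorization for one of boundedly many values of $\eta$. For $1\le i\le J^2$, put $\eta_i=\eta_0J^{-i}$, $L_i=x^{\eta_i}$ and $z_i=L_i^{200}$. The intervals $(z_i^{1/J},z_i]$ are disjoint. By inclusion--exclusion and the fundamental lemma, the proportion of $q\le Q$ having a prime factor in every one of them is at most $(1-1/J)^{J^2}+1/J$, provided $\eta_0$ is small in terms of $J$ and $x$ is large.

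By~\cite[Theorem 07]{HT}, the number of $q\le Q$ whose largest divisor composed of primes $\le u$ exceeds $u'$ is $O(Q\exp(-c\log u'/\log u))$, for $2\le u\le u'\le Q$ and an absolute $c>0$. We apply this with $u=z_i^{1/J}$ and $u'=L_i$. It follows that all but $O(Q/J+J^2e^{-cJ/200}Q)$ integers $q\le Q$ can be written, for some $i$, as $q_0q_1$ with $q_0\le L_i$ and $q_1$ free of primes $\le z_i$. The total number of exceptions is thus $O(Q/J)+o(Q)$, and $J$ is arbitrary.
\end{proof}

\end{document}
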